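\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\SEP}{\mathrm{SEP}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sm}{\operatorname{sum}}
\newcommand{\Prob}{$P|\mathrm{prec}|\sum_j w_jC_j$}

\title{The Approximation Threshold of Precedence-Constrained Scheduling\\ to Minimize Total Weighted Completion Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider non-preemptive scheduling of precedence-constrained jobs on identical machines to minimize total weighted completion time. The best known approximation ratio was $2+2\ln2+\eps$ [Li, FOCS 2017], and no hardness beyond $2$ was known. We give matching upper and lower bounds.

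Let $\rho$ be the limit of the integrality gap of the time-indexed LP as the number of machines grows. We give a randomized $(\rho+\eps)$-approximation for any number of machines and arbitrary job sizes. Building on the recent hardness of Uniform Sparsest Cut, we prove that a $(\rho-\eps)$-approximation is NP-hard. We also show that $2.068<\rho\le e$. In particular, the factor $2$ that is achievable on one machine is not achievable on parallel machines unless $\mathrm P=\mathrm{NP}$.
\end{abstract}

\section{Introduction}

Two basic problems with precedence constraints have long had $2$-approximations: makespan on identical machines \cite{Gra69}, and total weighted completion time on one machine \cite{HSSW97}. Matching hardness results are known for both, originally under a variant of the Unique Games Conjecture \cite{BK09,Sve10}.

Their common generalization, total weighted completion time on identical machines, has not been understood in the same way. Its approximation ratio went from $7$ \cite{HSSW97} to $4$ \cite{MQS98}, and it is discussed under the ninth open problem of Schuurman and Woeginger \cite{SW99}. Li \cite{Li17} obtained $2+2\ln2+\eps\approx3.387$ by rounding a time-indexed LP. This left two questions. Is $2$ the right answer here too? Can a stronger relaxation, or any other method, do better than the time-indexed LP? We answer both in the negative.

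\subsection{Definition of the Problem and Our Results}

In \Prob{} we are given $m$ identical machines and a set $J$ of $n$ jobs with a partial order $\prec$. Job $j$ has a size $p_j\in\Z_{>0}$ and a weight $w_j\ge0$. It must run without interruption on one machine, after all its predecessors have completed. The goal is to minimize $\sum_jw_jC_j$, where $C_j$ is the completion time of $j$.

Let $\gap_m$ be the integrality gap of the time-indexed LP of \cite{Li17} on instances with $m$ machines. The LP is recalled in Section~\ref{sec:lp}.

\begin{theorem}\label{thm:gap}
The limit $\rho=\lim_{m\to\infty}\gap_m$ exists, and $60/29\le\rho\le e$.
\end{theorem}

\begin{theorem}\label{thm:alg}
For every $\eps>0$, \Prob{} has a randomized polynomial-time $(\rho+\eps)$-approximation algorithm. The number of machines and the job sizes are arbitrary and part of the input.
\end{theorem}

\begin{theorem}\label{thm:hard}
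For every $\eps>0$, it is NP-hard to approximate \Prob{} within $\rho-\eps$.
\end{theorem}

So $\rho$ is the approximation threshold of the problem unless $\mathrm{NP}\subseteq\mathrm{BPP}$. We do not determine its numerical value, and the exponent of our running time grows very quickly with $1/\eps$. Theorem~\ref{thm:hard} uses one result from recent preprints \cite{Ope26,Bon26}, stated as Theorem~\ref{thm:cut}. Theorems~\ref{thm:gap} and~\ref{thm:alg} do not depend on it.

\subsection{Our Techniques}

An LP solution is a random schedule that always obeys the precedence constraints, but obeys the machine capacity only in expectation. It can \emph{pipeline}: a fraction of a job may start once the same fraction of its predecessors is done. We call a solution \emph{separated} if it never does this. We define $\rho$ as the worst ratio between separated and unrestricted solutions, and both of our bounds use only this definition.

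\paragraph{Hardness} We replace each job of a gap instance by many copies, and connect the copies through a layered graph. If the graph has a hidden ordered partition, the copies can imitate the LP solution. If the graph expands, every schedule is essentially separated.

\paragraph{Algorithm} We reduce the LP solution to a constant number $Q$ of scenarios, so that each job becomes a point of $\R^Q$. We then build a model instance with almost the same LP value. By the definition of $\rho$, the model has a good separated solution. The model must be simple enough that we can find this solution, and hard enough that the solution transfers to the real jobs.

Rounding all points to a grid does not achieve this. A long chain of short jobs may demand machines in bursts, and whether other jobs fit between the bursts depends on their sizes at arbitrarily small scales. With many machines, we show that at a suitable scale almost all volume is of two kinds. The first kind can be moved onto constantly many line segments, and a dynamic program schedules it at all scales together. The second kind is so diffuse that independent random shifts average out its bursts. With few machines no averaging is available. There we guess enough of an optimal schedule that only one line remains, and we schedule backwards in time.

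\subsection{Other Related Work}

Results that identify an approximation threshold with an integrality gap are known for constraint satisfaction \cite{Rag08} and for labeling problems \cite{MNRS08}. Rounding through a small model of the instance is due to Raghavendra and Steurer \cite{RS09}. For scheduling, Li \cite{Li17} gave a $(1+\sqrt2)$-approximation for unit jobs, and J\"ager and Warode \cite{JW23} gave a $3$-approximation with preemption.

Bazzi and Norouzi-Fard \cite{BN15} proposed a hardness hypothesis on layered graphs and used it to hide a pipeline in a scheduling instance. Jansen and Ohnesorge \cite{JO26} derived a statement of this kind from \cite{Ope26,Bon26}, and showed that $2$ is the threshold for makespan, even for moldable jobs. Our Lemma~\ref{lem:layer} is a version of the hypothesis and has the same starting point as theirs. We prove the form we need. Their algorithm also treats few and many machines separately, and reserves capacity for rejected jobs. Our guessing step follows the chain-breaking argument of Levey and Rothvoss \cite{LR16}. Section~\ref{sec:general} follows the decomposition of Sitters and Yang \cite{SY18}.

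\paragraph{Organization} Section~\ref{sec:lp} defines $\rho$ and proves the two numerical bounds. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}. Sections~\ref{sec:model} to~\ref{sec:few} give the algorithm for a bounded time horizon. Section~\ref{sec:general} removes this restriction and completes the proofs of Theorems~\ref{thm:gap} and~\ref{thm:alg}.

\section{Time-Indexed LP Relaxation and the Constant $\rho$}\label{sec:lp}

The LP has a variable $x_{j,t}\ge0$ for the event that $j$ completes at the integer time $t\in[p_j,T]$, where $T=\sum_jp_j$. It minimizes $\sum_{j,t}w_j\,t\,x_{j,t}$ subject to
\[
\sum_tx_{j,t}=1\ \ \forall j,\qquad
\sum_j\sum_{t\in[t',t'+p_j)}x_{j,t}\le m\ \ \forall t',\qquad
\sum_{t<t'+p_k}x_{k,t}\le\sum_{t<t'}x_{j,t}\ \ \forall t',\ j\prec k.
\]
We work with a continuous version in which a job stands for a batch of identical copies.

\begin{definition}
A \emph{batch instance} is a finite partially ordered set of jobs with real lengths $p_j\ge0$, widths $\omega_j\ge0$ and weights $w_j\ge0$. The \emph{volume} of $j$ is $\vol(j)=\omega_jp_j$. An ordinary instance has $\omega_j=1/m$ for all $j$.

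A \emph{timetable} is a vector $S\ge0$ of starting times with $S_j+p_j\le S_k$ whenever $j\prec k$. A bounded random timetable has \emph{cost} $\sum_jw_j\E[S_j+p_j]$, and its \emph{load} at time $t$ is $\sum_j\omega_j\Pr[S_j\le t<S_j+p_j]$. It is a \emph{fractional schedule} if its load never exceeds $1$. It is \emph{separated} if each job $j$ always runs inside a fixed window $[a_j,b_j]$, with $b_j\le a_k$ whenever $j\prec k$.

Let $\LP(I)$ and $\SEP(I)$ be the infimum costs of fractional schedules and of separated fractional schedules of $I$. From now on,
\[
\rho:=\sup\{\SEP(I)/\LP(I):\ I\text{ is a batch instance with }\LP(I)>0\}.
\]
\end{definition}

The $\alpha$-quantiles of the starting times of a fractional schedule, or of an LP solution, form a timetable $S(\alpha)$. Taking $\alpha$ uniform in $(0,1]$ turns an LP solution into a fractional schedule. Conversely, if the lengths are integers, rounding all starting times down preserves the precedence constraints and does not increase the maximum load. So for ordinary instances, LP solutions and fractional schedules that end by time $T$ are interchangeable.

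We often use the following operation, called \emph{pausing on $k$ machines}. Follow a timetable with a clock, and stop the clock whenever the next job to start finds all $k$ machines busy. Each job is delayed by at most $\sum_jp_j/k$, and later jobs are delayed at least as much as earlier ones.

\begin{lemma}\label{lem:smooth}
Suppose a random timetable has cost $Z$ and always ends by time $H$. Suppose it processes expected volume at most $(1+\sigma)\Delta$ in every interval of length $\Delta$, where $\sigma\le1/3$. Then there is a fractional schedule with load at most $1-\sigma$ and cost at most $Z+(\Delta+2\sigma(H+\Delta))\sum_jw_j$.
\end{lemma}
\begin{proof}
Delay all jobs by a common uniform amount in $[0,\Delta]$. The load is now at most $1+\sigma$. With probability $2\sigma/(1+\sigma)$, delay all jobs by a further $H+\Delta$.
\end{proof}

\begin{lemma}\label{lem:e}
$\gap_m\le e$ for every $m$.
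\end{lemma}
\begin{proof}
Given a timetable $S$, let $V_S(t)$ be the volume it processes before time $t$. Apply pausing on $m$ machines to the time reversal of $S$. When the clock shows time $t$ of $S$, the remaining volume is at most $V_S(t)$. The clock stops only while all machines are busy, so the remaining time is at most $t+V_S(t)$. Reversing time again gives a schedule with $C_j\le t+V_S(t)$ for $t=S_j+p_j$.

Apply this to $S(\alpha)$, where $\alpha\in(0,1]$ has density $e-e^\alpha$. Fix $j$, and let $f(\alpha)=S_j(\alpha)+p_j$ and $V(\alpha)=V_{S(\alpha)}(f(\alpha))$. Since $f$ is non-decreasing and the load is at most $1$, we have $\int_0^\alpha V(\beta)\,d\beta\le f(\alpha)$. Multiplying by $e^\alpha$ and integrating gives $\int_0^1(e-e^\beta)V(\beta)\,d\beta\le\int_0^1e^\alpha f(\alpha)\,d\alpha$. Hence $\E[C_j]\le e\int_0^1f(\alpha)\,d\alpha$.
\end{proof}

\begin{lemma}\label{lem:lower}
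$\rho\ge60/29$.
\end{lemma}
\begin{proof}
The instance is a chain. Its \emph{prefix} alternates $n$ jobs of volume $1/(3n)$ and length $n^{-2}$ with $n$ jobs of width $0$ and length $1/(9n)$. Next comes a \emph{block} of volume $2/3$ and length $n^{-2}$. The last job has length $0$ and carries the only weight, which is $1$. Each window in a separated schedule is at least as long as the job's length and its volume, so $\SEP\ge10/9$.

We describe a random timetable in the limit $n\to\infty$, which suffices by Lemma~\ref{lem:smooth}. When run without waiting, the prefix processes volume at rate $3$ for time $1/9$. Pick $\alpha\in[0,1]$ uniformly. Start the prefix at time $0$ if $\alpha\le1/3$, and at time $\alpha-5/54$ otherwise. The prefixes cause load $1$ until time $1/9$, and at most $1/3$ afterwards. They process volume $1/54$ during $[1/9,19/54]$.

The remaining capacity in that interval is $2/9$, which is exactly the volume of the blocks with $\alpha\le1/3$. Run them there in order of $\alpha$, so that block $\alpha$ ends by time $1/9+2\alpha/3+1/54$. For $\alpha>1/3$, run the block at time $\alpha+1/54$, when its prefix ends. These blocks add load $2/3$. The cost is at most
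\[
\frac1{54}+\int_0^{1/3}\Big(\frac19+\frac{2\alpha}3\Big)d\alpha+\int_{1/3}^1\alpha\,d\alpha=\frac{29}{54}.\qedhere
\]
\end{proof}

\section{Hardness of Approximation}\label{sec:hard}

We start from the hardness of Uniform Sparsest Cut \cite{Ope26}, in the form extracted by Bonnet \cite[Lemma 3]{Bon26}. We need only the following weaker version, which ignores very unbalanced cuts.

\begin{theorem}[\cite{Ope26,Bon26}]\label{thm:cut}
There is an absolute constant $\eta>0$ with the following property. For every integer $h$ there are a constant $W$ and a polynomial-time reduction from 3SAT to graphs with non-negative rational edge weights of total at most $W$. Let $\nu$ be the number of vertices. If the formula is satisfiable, some cut with at least $\eta\nu$ vertices on each side has weight at most $1$. Otherwise, every cut with at least $\nu/h$ vertices on each side has weight at least $h$.
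\end{theorem}

\subsection{Layered Graphs}

\begin{lemma}\label{lem:layer}
For all integers $K,Q$ and all $\delta>0$, there is a polynomial-time reduction from 3SAT to directed graphs with layers $X_0,\dots,X_K$ of equal size, and arcs from each layer to the next, such that:
\begin{itemize}
\item If the formula is satisfiable, there is a coloring $q$ of the vertices by $\{1,\dots,Q\}$ that is non-decreasing along arcs and gives each color at most a $1/Q+\delta$ fraction of each layer.
\item Otherwise, any sets $A\subseteq X_i$ and $B\subseteq X_{i+1}$ of density at least $\delta$ are joined by an arc.
\end{itemize}
\end{lemma}

\begin{proof}
Choose an integer $t$ large in terms of $K,Q,\delta$, and then an integer $d$ large in terms of $t$. In this proof, $O(\cdot)$ may depend on $K,Q,\delta$. Let $D=d^2$. Apply Theorem~\ref{thm:cut} with $h=t^2$ to obtain a vertex set $V$ and edge weights $u$. Let $\pi(v)$ be the distribution proportional to $h+\lceil\nu\deg_u(v)/W\rceil$. Then $\pi(v)\ge\deg_u(v)/((h+3)W)$, and $|U|/(2\nu)\le\pi(U)\le|U|/\nu+3/h$ for all $U\subseteq V$.

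A \emph{ticket} is a random map $\sigma:V\to V$. For $v'\ne v$, the probability that $\sigma(v)=v'$ is $u_{vv'}/(td\,\pi(v))$, rounded up to a multiple of $1/(\nu D)$. Each vertex is moved with probability $O_t(1/d)$. A ticket can be generated from one uniform element of $\{1,\dots,\nu D\}$. Let $\Sigma$ be the set of $D$-tuples of such elements.

Let $X_i=V^D\times\Sigma^{K-i}$, where $V$ carries the measure $\pi$. Replicating vertices makes all layers uniform and of the same polynomial size. On each set $\Sigma^{K-i}$, fix a regular expander of degree $O(1)$ in which every set of density $\delta/2$ has a neighborhood of density at least $1-\delta/8$ \cite{HLW06}. There is an arc from $(x,\tau)\in X_i$ to $(x',\tau')\in X_{i+1}$ if, for some $\sigma\in\Sigma$,
\begin{itemize}
\item $(\sigma,\tau')$ is a neighbor of $\tau$ in the expander, and
\item $x'_l\in\{x_l,\sigma_l(x_l)\}$ for all but $Cd/t$ coordinates $l$, where $C=C(\delta)$ is large.
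\end{itemize}

\paragraph{Completeness} Let $f(x)$ count the coordinates of $x$ on one side of the given cut. It is binomial with standard deviation $\Theta(d)$. Split its range into $Q$ intervals of probability $1/Q\pm O(1/d)$. Color each vertex by the lowest interval attained by $f$ on the vertices reachable from it, itself included. This coloring is non-decreasing along arcs.

Write each expander as a union of permutations, and start from a random vertex of $X_i$. For each of the $O(1)$ ways to choose a permutation at every step, the tickets encountered are independent of each other and of $x$. Apart from the $O(d/t)$ exceptional changes, a coordinate can cross the cut only in two ways. Either some ticket sends its initial value across, which has probability $O(1/(td)+1/D)$. Or two tickets move it in succession, which has probability $O_t(1/D)$.

So the largest change of $f$ over all paths has expectation $O(d/t)+O_t(1)=O(d/t)$. With probability $1-O(t^{-1/2})$, this change is less than $d/\sqrt t$ and $f(x)$ is at least $d/\sqrt t$ away from all boundaries between intervals. The color is then the interval of $f(x)$.

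\paragraph{Soundness} Let $A_0$ be the set of $x$ whose section in $A$ has density at least $\delta/2$. It has measure at least $\delta/2$. After the expander step, these sections have density at least $1-\delta/8$. So for all but a $\delta/4$ fraction of the $\tau'$, the pairs $(x,\sigma)$ available from $A$ have measure at least $\delta/4$. At least a $\delta/2$ fraction of the $\tau'$ have a section of measure at least $\delta/2$ in $B$. Fix a $\tau'$ with both properties.

Draw $(x,\sigma)$ conditioned on being available, and $x'$ conditioned on $(x',\tau')\in B$. We couple them one coordinate at a time, as in Marton's argument \cite{Mar86}. Let $\mu$ and $\mu'$ be the laws of $(x_l,\sigma_l)$ and of $x'_l$ given the earlier coordinates. Let $k_l$ be the sum of their relative entropies from the corresponding unconditioned laws. By the chain rule, $\sum_l\E[k_l]\le2\ln(4/\delta)$.

A density $\phi$ of relative entropy $k$ satisfies $\E(\sqrt\phi-1)^2\le k$. Hence $\E\big[|\phi-1|;\,|\phi-1|>\theta\big]\le6k/\theta$ for $\theta\le1$. We use this twice. First, for $U\subseteq V$ and $\theta=t/(2d)$,
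\[
\mu[x_l\in U]-\mu'[x_l'\in U]\le\frac td\min\{\pi(U),1-\pi(U)\}+O(k_ld/t).
\]
Second, give the pair $(v,v')$ capacity $\mu[x_l=v,\ \sigma_l(v)=v']$. With $\theta=1/2$, we see that the capacity leaving $U$ is at least $u(U,V\setminus U)/(2td)-O(k_l)$.

If both sides have at least $\nu/h$ vertices, this capacity is at least $t/(2d)-O(k_l)$. Otherwise the minimum in the display is at most $4/h$. By the max-flow min-cut theorem, some flow within the capacities carries the law of $x_l$ to $\mu'$, up to total variation distance $O(1/(td)+k_ld/t)$. We realize this flow by moving $x_l$ to $\sigma_l(x_l)$ with probability equal to the flow divided by the capacity. We then couple the result optimally with $\mu'$.

The expected number of coordinates with $x'_l\notin\{x_l,\sigma_l(x_l)\}$ is therefore at most $Cd/t$. So some outcome gives an arc from $A$ to $B$.
\end{proof}

\subsection{The Reduction}

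Fix $\rho'<\rho$ and a batch instance $I$ with $\SEP(I)>\rho'\LP(I)$. Increasing lengths, widths and weights does not decrease $\SEP$. By Lemma~\ref{lem:smooth}, a small increase has a small effect on $\LP$. So we may assume that all data are positive and rational, and by scaling that the lengths are integers.

The same lemma gives a fractional schedule of cost less than $\SEP(I)/\rho'$ whose load is bounded away from $1$. Replace it by the uniform distribution on $S(1/Q),\dots,S(Q/Q)$. For large $Q$, this has cost $Z<\SEP(I)/\rho'$ and load at most $1-\sigma$, for some $\sigma>0$.

Number the jobs $0,\dots,K$ consistently with $\prec$, and write $\omega_j=k_j/m_0$ with integers $k_j,m_0$. Apply Lemma~\ref{lem:layer} with a sufficiently small rational $\delta$. By replication, the layer size $N$ is large and $\delta N$ is an integer. For each $x\in X_j$, create $k_j$ jobs of size $p_j$ and weight $w_j/(k_jN)$. The jobs of $x\in X_j$ precede those of $y\in X_k$ if $j\prec k$ and $y$ is reachable from $x$. Take any integer $m$ with $(1-3\delta)m_0N\le m\le(1-2\delta)m_0N$.

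If the formula is satisfiable, start the jobs of $x\in X_j$ at time $S_j(q(x)/Q)$. This respects precedence, uses at most $(1+Q\delta)(1-\sigma)m_0N\le m$ machines, and costs at most $(1+Q\delta)Z$.

Suppose it is unsatisfiable, and consider any schedule. In each layer, discard the $\delta N$ vertices with the earliest first start and the $\delta N$ vertices with the latest last completion. Let $[a_j,b_j]$ be the interval spanned by the remaining jobs of layer $j$.

By soundness, any two sets of density $\delta$ in different layers are joined by a path. So if $j\prec k$, a discarded late vertex of $X_j$ precedes a discarded early vertex of $X_k$. This gives $b_j\le a_k$. Taking the starting time of a uniformly random remaining job in each layer now yields a separated fractional schedule of $I$. Hence the schedule costs at least $(1-2\delta)\SEP(I)$. So it is NP-hard to approximate within $\rho'$. Once Theorem~\ref{thm:gap} identifies $\rho$ with the limiting gap, this is Theorem~\ref{thm:hard}.

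Now use complete bipartite graphs between the layers instead. The lower bound on all schedules still holds, while the LP value is at most $Z$. Every sufficiently large $m$ arises for some $N$. With Lemmas~\ref{lem:e} and~\ref{lem:lower}, we obtain unconditionally
\begin{equation}\label{eq:range}
60/29\le\rho\le\liminf_{m\to\infty}\gap_m\le e.
\end{equation}

\section{Modeling a Fractional Schedule}\label{sec:model}

From now on, $1/\eps$ is a sufficiently large integer and $O(\cdot)$ hides absolute constants. The word \emph{constant} means bounded in terms of $\eps$. This section and the next two prove the following.

\begin{proposition}\label{prop:bounded}
Let an instance have a schedule of makespan at most $H$, and let $Z$ be the least cost of such a schedule. In time polynomial in the input size and $H$, we can find a random schedule of expected cost at most $\rho Z+O(\eps)H\sum_jw_j$. If $m\ge\eps^{-4}$, then $Z$ may be taken to be the least cost of a fractional schedule that ends by time $H$.
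\end{proposition}

Scale so that $H=1$ and $\sum_jw_j=1$. The total volume is then at most $1$. All sizes are multiples of an inverse-polynomial \emph{time unit}. We refine this unit by constant factors when needed, so that it divides all our constants.

\paragraph{Scenarios} Take a fractional schedule of cost at most $Z$ that ends by time $1$. Let $Q=\eps^{-2}+2$. By Carath\'eodory's theorem, some distribution on $Q$ of its timetables has the same cost and the same expected volume in each interval $[i\eps^2,(i+1)\eps^2)$. We call these timetables \emph{scenarios}.

For $x\in\R^Q$, write $\min(x)$, $\max(x)$ and $\sm(x)$ for the minimum, maximum and sum of its coordinates. Write $x+c$ for $x+c\one$ when $c$ is a scalar. Inequalities are coordinatewise and distances are in $\ell_\infty$. Let $s_j\in[0,1)^Q$ list the starting times of $j$ in the scenarios, and let $f_j=s_j+p_j$. If $j\prec k$, then $f_j\le s_k$, and every chain strictly between $j$ and $k$ has length at most $\min(s_k-f_j)$.

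\begin{definition}
A \emph{time map} is a function $\Phi:\R^Q\to\R$ with $\Phi(0)\ge0$ and
\begin{equation}\label{eq:map}
\Phi(y)\ge\Phi(x)+\min(y-x)\qquad\text{whenever }x\le y.
\end{equation}
A \emph{model} is a finite set of batches. Batch $b$ has a length $p_b>0$, a width $\omega_b$, and endpoints $u_b,v_b\in[0,2]^Q$ with $u_b+p_b\le v_b$. We require the following. If a scenario $q$ is drawn and every $b$ starts at time $(u_b)_q$, then each interval of length $\eps$ receives expected volume at most $\eps+O(\eps^2)$.
\end{definition}

The requirement holds whenever the batches arise by moving the volume of the jobs by $O(\eps^2)$ in each scenario and inflating it by a factor of at most $1+\eps$. All our models arise this way.

A non-negative function that satisfies \eqref{eq:map} on a finite set $X\subseteq[0,2]^Q$ containing $0$ extends to a time map. Let $\Phi(y)$ be the largest of $\min(y)$ and the values $\Phi(x)+\min(y-x)$ for $x\in X$ with $x\le y$. We always use this extension. The next lemma is the only place where the definition of $\rho$ enters the algorithm.

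\begin{lemma}\label{lem:exist}
Every model has a time map $\Phi$ with
\begin{equation}\label{eq:cost}
\Phi(2\cdot\one)=O(1/\eps)\qquad\text{and}\qquad\sum_jw_j\Phi(f_j+\eps)\le\rho Z+O(\eps),
\end{equation}
and random starting times such that each $b$ runs inside $[\Phi(u_b),\Phi(v_b)]$ and the load is at most $1-4\eps$.
\end{lemma}
\begin{proof}
Let $X$ consist of $0$, $2\cdot\one$, all endpoints, and all points $f_j+\eps$. We build a batch instance. Each $x\in X$ is a job of length and width $0$. Between distinct points $x\le y$, put a job of width $0$ and length $\min(y-x)$. Between $u_b$ and $v_b$, put $b$ with its width divided by $1-4\eps$. Put weight $w_j$ on $f_j+\eps$ and weight $\eps$ on $2\cdot\one$.

Each coordinate gives a timetable, so $\LP\le Z+O(\eps)$ by Lemma~\ref{lem:smooth}. Since $\rho\le e$, there is a separated schedule of cost at most $\rho Z+O(\eps)=O(1)$. Let $\Phi(x)$ be the earliest starting time of $x$ in this schedule.
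\end{proof}

We can compute such a solution for models of a special form. A \emph{line} is a set of jobs of width $1/m$ with \emph{nominal times} $z_j$, which are multiples of the time unit. Their endpoints are $u_j=P(z_j)$ and $v_j=P(z_j+p_j)$, where $P(z)=a+zd$ for vectors $a$ and $d\ge\one$. We require that the nominal intervals $[z_j,z_j+p_j)$ containing any one point have constant total width.

\begin{lemma}\label{lem:plan}
Let $1/g$ be a constant integer. Suppose a model consists of constantly many lines and of \emph{free} batches of length at least $g$. In polynomial time we can find a time map satisfying \eqref{eq:cost}, and for each batch $b$ a random \emph{reservation}, which is an interval of length $(1+\eps)p_b$, such that:
\begin{enumerate}
\item[(a)] The reservation of $b$ lies in $[\Phi(\lfloor u_b\rfloor),\Phi(\lceil v_b\rceil)]$, where points are rounded to $g\Z^Q$.
\item[(b)] The load of the reservations is at most $1-3\eps$.
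\item[(c)] Jobs on lines may receive no reservation, but the expected volume of such jobs is at most $\eps^2$.
\item[(d)] If $j,k$ are on one line and $z_j+p_j\le z_k$, then every reservation of $k$ starts at least $z_k-z_j-p_j$ after every reservation of $j$ ends.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to find intervals of length at least $(1-\eps)p_b$, and then multiply all times by $1+3\eps$. Round all times in the solution of Lemma~\ref{lem:exist} down to multiples of the time unit, and call the result the \emph{reference}.

We guess the values of the reference $\Phi$ on $g\Z^Q\cap[0,2]^Q$. Their extension is at most the map of Lemma~\ref{lem:exist} on $[0,2]^Q$, so it satisfies \eqref{eq:cost}. Trim the executions of free batches to multiples of $\eps g/2$, and round their load up to multiples of $\eps/2$. This load is a step function with constantly many steps, and we guess it too. An LP then finds distributions for the free batches that fit under it. There are polynomially many guesses. Among those for which this LP and the dynamic program below succeed, we keep the one that minimizes $\sum_jw_j\Phi(f_j+\eps)$.

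\paragraph{The dynamic program} Measure time in time units. A \emph{clock} for a line is a non-decreasing $1$-Lipschitz function $\phi$ from integer times to integer nominal times. We allow job $j$ to use $[t,t')$ only if $z_j<\phi(t)$ and $\phi(t')\le z_j+p_j$. This guarantees (d).

Let $B$ be a large constant power of two. By refining the unit, assume $p_j\ge B$ for all $j$. Take a complete binary tree of time intervals. Its root has length $2L$, where $L$ is a power of two exceeding the reference makespan and every $Bp_j$. The root starts at $-o$, and we try all offsets $o\in\{0,\dots,L-1\}$. Each node is divided into $B^2$ equal \emph{cells}, and cells of leaves have length $1$.

A node $[t_1,t_2)$ with cell length $c$ \emph{owns} the jobs that satisfy
\[
Bc\le p_j<2Bc,\qquad\phi(t_1)\le z_j,\qquad z_j+p_j\le\phi(t_2).
\]
A job has at most one owner. It may be assigned fractionally, to a total extent of at most $1$, to runs of $\lfloor p_j/c\rfloor-1$ consecutive cells of its owner that obey (a) and the clock rule.

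A state consists of a node, the values of all clocks at its cell boundaries, and the load that its ancestors have allotted on each of its cells. A transition chooses the clock values at the cell midpoints, and the load this node allots on each cell. Allotments are multiples of $\eps/(2\ell)$, where $\ell$ is the number of levels of the tree. The reward is the largest volume of owned jobs that fits in the allotments, which is the value of an LP. At the leaves we check that the allotments and the guessed free load sum to at most $1-3\eps$. States and transitions consist of constantly many numbers from polynomial ranges. So we can maximize the total reward in polynomial time.

\paragraph{Bounding the lost volume} For each line, let $T(z)$ be the reference value of $\Phi(P(z))$, so $T(z+1)\ge T(z)+1$. Let the clock move from $z$ to $z+1$ during $[T(z),T(z)+1]$. In the reference, $j$ runs inside $I_j=[T(z_j),T(z_j+p_j)]$.

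If $I_j$ lies inside a node at the level of $j$, that node owns $j$. Trim each execution of $j$ to the run that begins at the first cell boundary strictly after its start. This run is allowed. Rounding up the allotments adds load at most $\eps/2$ in total.

For a random offset, $I_j$ fails to lie in such a node with probability at most $|I_j|/(B^2c)\le2|I_j|/(Bp_j)$. The expected lost volume is therefore at most $(2/B)\sum_j|I_j|/m$. On each line, the intervals $I_j$ covering one time belong to jobs of constant total width. So, in the original scale, $\sum_j|I_j|/m$ is a constant independent of $B$. A large $B$ gives (c).
\end{proof}

\section{Scheduling on Many Machines}\label{sec:many}

In this section $m\ge\eps^{-4}$. We solve the LP with horizon $H$ and take its scenarios. We shall \emph{drop} jobs of expected total volume $O(\eps^2)$, and insert them at the end.

\subsection{Decomposing the Jobs}

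Let $\kappa=\eps^2/Q^2$. Choose integers $M$, $1/\theta$, $r$ and $1/\xi$ in this order, each sufficiently large and divisible in terms of $\eps$ and the previous ones. For some $\delta_0=\xi^i$ with $0\le i<\eps^{-2}$, the jobs with size in $(\xi\delta_0,\delta_0)$ have volume at most $\eps^2$. Drop them and set $g=\xi\delta_0$. Each remaining job is \emph{long} ($p_j\ge\delta_0$) or \emph{short} ($p_j\le g$).

Partition $[0,1)^Q$ into cubes of side $\delta_0M^{-i}$ at each level $i\ge0$. The \emph{mass} of a cube is the volume of the short jobs $j$ with $s_j$ in it. Cubes of one level are partially ordered by their lower corners. A totally ordered set of them is a \emph{path}. A cube is \emph{narrow} if some path of its children carries at least a $1-\eps^2$ fraction of its mass, and \emph{spread} otherwise. It is \emph{deep} if at least $r$ of its proper ancestors are spread.

\begin{claim}
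Every path of deep cubes has mass at most $\theta\eps^2$. At some level $i<r/\eps^2$, the spread cubes that are not deep have total mass at most $\eps^2$.
\end{claim}
\begin{proof}
Fix a path. For a cube $A$, sum the masses of the path's cubes inside $A$, dividing each by $1-\eps^2$ once for each of its spread proper ancestors contained in $A$. The children of $A$ that meet the path themselves form a path. So by induction from the bottom, this sum is at most the mass of $A$. A path of deep cubes therefore has mass at most $(1-\eps^2)^r\le\theta\eps^2$. For the second statement, each point lies in at most $r$ spread cubes that are not deep.
\end{proof}

Fix such a level, and let $\delta$ be the side of its cubes. Drop the short jobs in spread cubes that are not deep. In each narrow cube that is not deep, drop the short jobs outside its path of children. A deep cube is \emph{light} if its mass is at most $\theta\delta$, and \emph{heavy} otherwise. A path has at most $Q/\delta$ cubes, of which at most $\eps^2/\delta$ are heavy.

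We now group the remaining jobs into \emph{regions}. The short jobs of a deep cube form one region. The long jobs that start in a cube form one region, and they are pairwise incomparable. The other narrow cubes are cut into nearly straight pieces, as follows.

\paragraph{Straightening a narrow cube} Join the lower corner of the cube, the lower corners along its path, and its upper corner by a monotone polygonal curve $\gamma$. Parametrize $\gamma$ by $\sm(\cdot)$. It is then $1$-Lipschitz in $\ell_2$ on an interval of length $Q\delta$. Let $\gamma_N$ be its linear interpolation with $N$ equal pieces.

Along $N=1,\kappa^{-2},\kappa^{-4},\dots$, the derivatives $\gamma_N'$ form a martingale bounded by $1$ in $\ell_2$. So among the first $\kappa^{-4}$ values of $N$ there is one for which $\|\gamma'_{N/\kappa^2}-\gamma'_N\|_2^2$ has mean at most $\kappa^4$. By the Cauchy--Schwarz inequality, the largest distances between $\gamma_{N/\kappa^2}$ and $\gamma_N$ on the $N$ pieces sum to at most $\kappa^2Q\delta$. Also, $\gamma$ is within $\kappa^2Q\delta/N$ of $\gamma_{N/\kappa^2}$.

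Assign each job to the piece containing the lower corner of its child cube. Each piece is a region. Let $h_i$ be the largest distance from a point $s_j$ of piece $i$ to the chord of that piece. Since $M\ge N/\kappa^2$,
\begin{equation}\label{eq:straight}
\textstyle\sum_ih_i\le3\kappa^2Q\delta.
\end{equation}

Order regions by their cubes. Within a cube, order them along the curve, with the long jobs last. If $j\prec k$, then the region of $j$ equals or precedes the region of $k$.

\subsection{Constructing the Model}

Each region $R$ will have a \emph{tolerance} $\beta_R$, and the tolerances along any chain of regions will sum to $O(\eps^2)$. Let $E_R$ be $\beta_R$ plus twice the largest sum of tolerances on a chain strictly below $R$. Then
\begin{equation}\label{eq:shift}
0\le E_R-\beta_R,\qquad E_R+\beta_R=O(\eps^2),\qquad E_R+\beta_R\le E_{R'}-\beta_{R'}\quad\text{if }R<R'.
\end{equation}
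We translate region $R$ by $E_R$. This leaves room to distort each region separately by $\beta_R$.

\paragraph{Long jobs} A long job $j\in R$ is a free batch with endpoints $s_j+E_R$ and $f_j+E_R$. We set $\beta_R=g$.

\paragraph{Pieces and heavy cubes} Each of these regions becomes a line. Consider a piece whose chord goes from $a$ to $a+D$. Let $\ell=\sm(D)$, and let $q$ minimize $D_q$. Define
\[
\zeta(x)=x_q+\kappa\sm(x),\qquad d=\frac{D+\kappa\ell}{\zeta(D)},\qquad P_0(z)=a+(z-\zeta(a))d.
\]
Then $\one\le d\le(2/\kappa)\one$. If $s_j=a+tD+y$ with $t\in[0,1]$ and $\|y\|\le h_i$, then $P_0(\zeta(s_j))=a+tD+t\kappa\ell+\zeta(y)d$. So $P_0(\zeta(s_j))$ is within $\kappa\ell+5h_i/\kappa$ of $s_j$. By \eqref{eq:straight}, these errors sum to $O(\kappa Q\delta)$ over the pieces of a cube. For a heavy cube with lower corner $a$, take $\zeta(x)=x_1$ and $d=\one$. The error is then at most $\delta$.

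In both cases, $\zeta(y)-\zeta(x)\ge\min(y-x)$ for $x\le y$, so the times $\zeta(s_j)$ form a timetable of $R$. Pause it on $2m/(\kappa\eps^2)$ machines to obtain the nominal times $z_j$. For $j\prec k$ in $R$,
\begin{equation}\label{eq:nominal}
z_k-z_j-p_j\ge\min(s_k-f_j).
\end{equation}
The line is given by $P=P_0+E_R$. Let $\beta_R$ be the error above plus $\eps^2\vol(R)+4g/\kappa$. Then $\lfloor u_j\rfloor$ and $\lceil v_j\rceil$ are within $\beta_R$ of $s_j+E_R$ and $f_j+E_R$, respectively.

\paragraph{Light cubes} Let $A=\kappa\delta$, $B=\eps A/5$ and $\Lambda=\kappa B/4$. Note that $\Lambda$ is a multiple of $g$. For each $x\in\Lambda\Z^Q$ there is a free batch, called \emph{container} $x$, with length $\Lambda$ and endpoints $x$ and $x+\Lambda$. Only containers of positive width belong to the model. Write $[x]$ for $x$ rounded down to $\Lambda\Z^Q$, and let $Y$ be uniform in $[0,B]^Q$.

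Consider a short job $j$ of a light cube $R$ with lower corner $a$. Let $\tilde s_j=s_j+E_R$ and $o_j=\kappa\sm(s_j-a)$. For each lattice point $x$ and each multiple $c$ of $\Lambda$ in $[o_j-2B,\ o_j+A+2B]$, job $j$ adds
\begin{equation}\label{eq:width}
\frac{\vol(j)}A\Pr\big[\,[\tilde s_j+Y]=x\,\big]
\end{equation}
to the width of container $x+c$. The volume it adds is at most $(A+5B)\vol(j)/A=(1+\eps)\vol(j)$, and all of it lies within $O(\kappa Q\delta)$ of $\tilde s_j$. We set $\beta_R=10\kappa Q\delta$.

\medskip
A chain of regions meets at most $Q/\delta$ cubes, of which at most $\eps^2/\delta$ are heavy. Since $g/\delta$ is sufficiently small, its tolerances sum to $O(\kappa Q^2+\eps^2)=O(\eps^2)$. So we have a model, and we apply Lemma~\ref{lem:plan} to it.

\subsection{Rounding and Analysis}

We give the jobs random tentative intervals with two properties:
\begin{enumerate}
\item[(i)] Job $j\in R$ runs inside $[\Phi(s_j+E_R-\beta_R),\ \Phi(f_j+E_R+\beta_R)]$.
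\item[(ii)] If $j\prec k$, then $k$ starts at least $\min(s_k-f_j)$ after $j$ ends.
\end{enumerate}
By \eqref{eq:map} and \eqref{eq:shift}, (i) implies (ii) for jobs in different regions.

Each long job and each job on a line independently draws a reservation, and is dropped if it gets none. Lemma~\ref{lem:plan} and \eqref{eq:nominal} give (i) and (ii) for these jobs. The next lemma handles the rest.

\begin{lemma}\label{lem:light}
The short jobs of the light cubes can be given intervals satisfying (i) and (ii), independently for different cubes, so that each cube uses at most $\eps^4m$ machines. At every time, their expected load is at most $1+\eps$ times the load of the container reservations.
\end{lemma}
\begin{proof}
Say that a container \emph{runs} during the first $\Lambda$ of its reservation. A container $x$ of width $0$ runs from time $\Phi(x)$. Let $\psi_t(x)\in[0,\Lambda]$ be the expected amount of container $x$ that has run by time $t$. Define
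\[
F_t(x)=\inf\{c:\Phi(x-c)\le t\},\qquad
G_t(x)=\sum_{i<0}\big(\Lambda-\psi_t([x]+i\Lambda)\big)-\sum_{i\ge0}\psi_t([x]+i\Lambda).
\]
Both measure how far $x$ is ahead of time $t$. The first does so according to $\Phi$, and the second according to the containers.

The function $F_t$ is monotone and satisfies $F_t(x+c)=F_t(x)+c$. At time $t$, container $x$ has finished if $F_t(x)<-\Lambda$, and has not started if $F_t(x)>0$. Hence $|G_t-F_t|\le2\Lambda$. The containers $[x]+i\Lambda$ have disjoint windows, so $-\partial_tG_t(x)\in[0,1]$ is the probability that one of them is running.

Let $\bar G_t(x)=\E\,G_t(x+Y)$. For $x\le y$, the laws of $x+Y$ and $y+Y$ have total variation distance at most $\sm(y-x)/B$. Treating $F_t$ and $G_t-F_t$ separately gives
\begin{equation}\label{eq:G}
\bar G_t(y)-\bar G_t(x)\ge\min(y-x)-\frac{4\Lambda}B\sm(y-x)=\min(y-x)-\kappa\sm(y-x).
\end{equation}

Each light cube draws a uniform $U\in[0,A]$. For each of its jobs, let
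\[
t_j=\min\{t:\ \bar G_t(\tilde s_j)+o_j+U\le0\}.
\]
The terms $o_j$ cancel the loss in \eqref{eq:G}, and $\bar G_t$ is non-increasing and $1$-Lipschitz in $t$. So $t_k-t_j\ge\min(s_k-s_j)$ for $j\prec k$ in the cube, which is (ii). Also $|F_{t_j}(\tilde s_j)|<5\kappa Q\delta$, so $t_j$ lies between $\Phi(\tilde s_j-\beta_R/2)$ and $\Phi(\tilde s_j+\beta_R/2)$.

\paragraph{Comparing with the containers} The density of $t_j$ at time $t$ is $-\partial_t\bar G_t(\tilde s_j)/A$ if $-\bar G_t(\tilde s_j)\in[o_j,o_j+A]$, and $0$ otherwise. Consider the first case, and let $x$ be a possible value of $[\tilde s_j+Y]$. Then $|F_t(x)-\bar G_t(\tilde s_j)|\le B+3\Lambda$. A container $x+c$ that may be running has $F_t(x)+c\in[-\Lambda,0]$, so $c\in[o_j-2B,\ o_j+A+2B]$. These are containers to which $j$ contributed in \eqref{eq:width}. Therefore
\[
\sum_j\vol(j)\cdot(\text{density of $t_j$ at }t)\le\sum_x\omega_x\Pr[x\text{ is running at }t]=:\mu(t).
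\]

Finally, let $\lambda=\eps\Lambda/2$. In each cube, pause the times $t_j$ on $\lfloor\eps^4m\rfloor$ machines. The delay is at most $2\theta\delta/\eps^4\le\eps\lambda-g$. Then delay the whole cube by a further independent uniform amount in $[0,\lambda]$. Properties (i) and (ii) hold after these delays.

Given $U$, job $j$ covers time $t$ with probability at most $p_j/\lambda$, and only if $t_j\in[t-(1+\eps)\lambda,t]$. So the expected load at $t$ is at most $\lambda^{-1}\int_{t-(1+\eps)\lambda}^t\mu(t')\,dt'$. A container running at such a time $t'$ still holds its reservation at time $t$. The bound follows.
\end{proof}

\paragraph{Obtaining the final schedule} At any time, the fraction of the machines requested by the tentative intervals has mean at most $1-2\eps$. It is a sum of independent terms in $[0,\eps^4]$, one for each light cube and one for each other job.

Drop a job if more than $(1-\eps)m$ tentative intervals contain its starting time. Condition on the randomness of the job's own term. By Chebyshev's inequality, the job is dropped with probability at most $\eps^4/(\eps/2)^2=4\eps^2$. So the expected volume of all dropped jobs is $O(\eps^2)$. The surviving intervals fit on $(1-\eps)m$ machines.

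Start each dropped job as soon as its predecessors end, ignoring capacity. A surviving job $k$ starts no earlier than $\Phi(s_k)\ge\min(s_k)$. Together with (ii), this shows that no surviving job is delayed. By (i), \eqref{eq:shift} and \eqref{eq:map}, every job $j$ then ends by time $\Phi(f_j+\eps)$.

Now keep the machines and the order of the surviving jobs. Run all jobs as early as possible, placing the dropped ones greedily on the remaining machines, of which there are at least $\eps m$. Trace back a critical chain from any job, as in \cite{Gra69}. The job is delayed by at most the time during which all these spare machines are busy. This time has expectation $O(\eps^2)/\eps$. By \eqref{eq:cost}, the expected cost is at most $\rho Z+O(\eps)$.

\section{Scheduling on Few Machines}\label{sec:few}

In this section $m<\eps^{-4}$. Let $\delta=\eps^2$ and $\lambda=\eps^4/Q$. We choose constants $\xi<h<\tau\le\eps\lambda/2$ such that $h$ divides $\lambda$, and $h/\tau^2$ and $\xi/h$ are sufficiently small in terms of $\eps$.

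Here a job is \emph{long} if $p_j\ge\tau/\eps$, and \emph{short} otherwise. A short job is \emph{medium} if $p_j\ge\xi$. The total length of all jobs is at most $m$. By trying constantly many choices with disjoint medium ranges, we can make the total length of the medium jobs sufficiently small in terms of $\eps$.

\subsection{Constructing the Model}

\paragraph{Pinning long chains} Divide $[0,1)$ into cells of length $\delta$, and fix an optimal schedule of makespan at most $1$. For each job we maintain a range of cells that contains its starting time in this schedule. A job is \emph{pinned} if its range is a single cell.

Suppose some chain of length at least $\xi$ consists of unpinned jobs with the same range. Guess the cell of the job containing the midpoint of the chain. Update the ranges of this job, its predecessors and its successors. Jobs of total length at least $\xi/2$ lose a cell. So there are at most $2m/(\xi\delta)$ rounds, and we can try all sequences of guesses. At the end, every chain of unpinned jobs has length at most $\xi/\delta^2$, and all long and medium jobs are pinned.

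Solve the LP with horizon $H$ restricted to these ranges, and take its scenarios. Define $s'_j$ by
\[
(s'_j)_q=\operatorname{median}\big((s_j)_q-\delta,\ (s_j)_1,\ (s_j)_q+\delta\big).
\]
This map is monotone, commutes with adding scalars, and moves points by at most $\delta$. So $s'_j+p_j\le s'_k$ whenever $j\prec k$. Let $z_j=(s_j)_1$. Every pinned job has $s'_j=z_j\one$.

\paragraph{The batches} Round $s'_j$ down to a point $a\in\delta\Z^Q$. If all coordinates of $a$ are equal, we call $j$ \emph{central}. Otherwise $j$ belongs to \emph{class} $a$. Class jobs are unpinned.

Let $\bar a$ be $a$ with each coordinate raised to at least $\min(a)+\delta$. Class $a$ becomes one batch with the volume of the class. It has length $\lambda$ and endpoints $u_a=\bar a+\lambda\sm(a)/\delta$ and $v_a=u_a+\lambda$.

Let $P(z)=(z+Q\lambda\lfloor z/\delta\rfloor)\one$. Divide $[0,1)$ into \emph{slots} of length $h$. Slot $[z,z+h)$ becomes a batch, called a \emph{burst}, with length $\eps h$ and endpoints $P(z)$ and $P(z)+\eps h$. It holds the volume of the short central jobs with $z_j$ in the slot. It also holds the part of the volume of each long job for which $[z_j,z_j+p_j)$ overlaps the slot.

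This is a model without lines. Apply Lemma~\ref{lem:plan} with $g=\eps h$. All endpoints are grid points.

The \emph{window} of a short job is $[\Phi(u_b),\Phi(v_b)]$, where $b$ is its batch. The window of a long job is $[\Phi(P(z^-)),\Phi(P(z^+))]$, where $z^-$ and $z^+$ are the first and last multiples of $h$ in $(z_j,z_j+p_j)$.

\begin{claim}\label{clm:windows}
If $j\prec k$, then either they are short jobs of the same batch, or the window of $j$ ends no later than the window of $k$ begins.
\end{claim}
\begin{proof}
For two central jobs this follows from $z_j+p_j\le z_k$. For distinct classes $a\le a'$ we have $v_a\le u_{a'}$. For a multiple $z$ of $h$, we have $P(z)+\eps h\le u_a$ if $z<\min(a)+\delta$, and $v_a\le P(z)$ if $z\ge\max(a)$.

A central successor of a job in class $a$ has $z_k\ge\max(a)$. A central predecessor has $z_j<\min(a)+\delta$. If the predecessor is long, it is pinned, so even $z_j+p_j<\min(a)+\delta$.
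\end{proof}

\subsection{Rounding and Analysis}

\paragraph{Assigning jobs to steps} Divide time into $O(1/(\eps\tau))$ \emph{steps} $[(i-1)\tau,i\tau)$. For each slot $[z,z+h)$, call the interval of length $(1-\eps)h$ that starts at $\Phi(P(z)+\eps h)$ its \emph{rest}. No burst runs during a rest. Let $L_i$ be the total length of rests within step $i$, so $\sum_iL_i\le1$. Let $y_i$ be the expected total width of the class reservations that cover all of step $i$, so $y_i\le1-3\eps$.

\begin{itemize}
\item A class reservation covers whole steps of total length at least $\lambda$. Distribute the jobs of the class, in topological order, over steps according to the expected volume reserved in this way.
\item Distribute the short jobs of a burst, in topological order, over steps in proportion to the expected volume that the burst processes in each.
\item Assign a long job $j$ to all steps contained in its window. Let $p'_j$ be the sum of $L_i$ over these steps. Then $p'_j\ge(1-\eps)(p_j-2h)-2\tau\ge(1-4\eps)p_j$.
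\end{itemize}

We schedule long jobs with lengths $p'_j$, and restore their lengths at the end by stretching time by $1+O(\eps)$. By Claim~\ref{clm:windows}, comparable jobs go to disjoint sets of steps in the right order. The only exception is that two class jobs, or two short central jobs, may share a step.

Let $\eta_i$ denote any quantity that is at most $h/\tau$ plus the total medium length in step $i$, times a factor that depends on $\eps$ but not on $\tau,h,\xi$. Our choices give $\sum_i\eta_i\le\eps$. In step $i$, the class jobs have volume at most $y_i\tau+\eta_i$, and their chains have length at most $\eta_i$. The rests between the bursts that run in step $i$ lie within the step. So chains of short central jobs in the step have length at most $L'_i:=(1+2\eps)L_i+\eta_i$.

Let $V_i$ be the volume of these short central jobs, and let $n_i\le m/\tau$ be the number of long jobs in the step. Each rest that meets the step, except possibly the first, is preceded within the step by the entire burst of its slot. That burst holds volume $h/m$ for each of the $n_i$ long jobs. Bursts have load at most $1-y_i$ during the step, so
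\begin{equation}\label{eq:step}
V_i+n_iL_i/m\le(1-y_i)(\tau-L_i)+\eta_i.
\end{equation}

\paragraph{Scheduling backwards} We build the schedule in reverse time, with the precedence order reversed, from the last step to the first. A machine is \emph{free} if it is not running a long job. Step $i$ proceeds as follows.
\begin{enumerate}
\item Start the long jobs whose highest step is $i$, each as soon as a machine is free.
\item Let $k=\lceil(1-y_i)m\rceil$. Run the short central jobs greedily on $k$ dedicated free machines, or on all free machines while there are fewer than $k$. Run the class jobs greedily on the other free machines. Once the short central jobs are done, give all free machines to the class jobs.
\item If less than $L_i$ time has passed since item 2 began, wait until $L_i$ time has passed.
\end{enumerate}
By item 3, each long job finishes within its steps. So the reversed schedule is feasible.

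\begin{claim}\label{clm:free}
The total free machine time during step $i$ is at most $m(\tau+4\eps L_i+\eta_i)-n_iL_i$.
\end{claim}
\begin{proof}
No machine is free while item 1 waits. If item 3 waits, the free machine time is at most $mL_i$, and \eqref{eq:step} gives the claim. Assume it does not wait.

Whenever a dedicated machine is idle, all available short central jobs are running. So the longest remaining chain shrinks, and at most $k-1$ dedicated machines are idle. The dedicated machine time is therefore at most $m(V_i+(1-y_i)L'_i)$.

It remains to bound the machine time offered to class jobs. If they finish last, this is at most $m(y_i\tau+\eta_i)$, since their chains are short. Otherwise they are offered at most $m-k\le y_im$ machines, and only while all $k$ dedicated machines are present. By the previous paragraph and \eqref{eq:step}, that period has length at most $V_i/(1-y_i)+L'_i\le\tau+2\eps L_i+\eta_i$.

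In both cases the total is at most $m\big(V_i+(1-y_i)L_i+y_i\tau+4\eps L_i+\eta_i\big)$. Now apply \eqref{eq:step}.
\end{proof}

When the backward process reaches step $i$, the remaining work of the long jobs is at most $\sum_{i'\le i}n_{i'}L_{i'}$. By Claim~\ref{clm:free}, the remaining time is at most $i\tau+O(\eps)$. So in the forward schedule, a job whose highest step is $i$ completes by time $i\tau+O(\eps)$.

That step meets the job's window, and the window ends by time $\Phi(f_j+\eps)$. Hence $i\tau\le\Phi(f_j+\eps)+\tau$. By \eqref{eq:cost}, the cost is at most $\rho Z+O(\eps)$. This completes the proof of Proposition~\ref{prop:bounded}.

\section{Handling an Arbitrary Time Horizon}\label{sec:general}

Compute a $4$-approximate schedule \cite{MQS98}, with completion times $G_j$. Let $K=1/\eps$, choose $u\in\{0,\dots,K^2-1\}$ uniformly, and let $T_i=2^{u+iK^2}$ for $i\in\Z$. Partition the jobs into the groups $J_i=\{j:T_{i-1}<G_j\le T_i\}$. The order of the groups respects precedence, and their optimal costs sum to at most the optimum.

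Any schedule of $J_i$, integral or fractional, can be \emph{truncated} as follows. Move each job that starts after time $KT_i$ to its position in the $4$-approximate schedule, shifted by $(K+1)T_i$. The result is feasible and ends by time $(K+2)T_i$. No completion time grows by more than a factor $1+2\eps$.

Let $\eps'=\eps/((K+2)2^{K^2})$. In $J_i$, round the sizes up to multiples of $\lceil\eps'T_i/n\rceil$. For fixed machine assignments and orders, this increases each completion time by at most $2\eps'T_i$. After rescaling, the horizon is a constant times $n$. Apply Proposition~\ref{prop:bounded} with parameter $\eps'$, restore the sizes, and truncate. Since $T_i\le2^{K^2}G_j$ for $j\in J_i$, the additive error is $O(\eps)\sum_{j\in J_i}w_jG_j$.

Concatenate the schedules of the groups. A job $j\in J_i$ is delayed by at most $2(K+2)T_{i-1}$. Over the choice of $u$, the threshold $T_{i-1}$ below $G_j$ has expectation at most $2G_j/K^2$. So the expected delay is $O(\eps)G_j$, and the expected cost is at most $\rho+O(\eps)$ times the optimum.

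Finally, let $m\ge(\eps')^{-4}$. Repeat the argument without rounding the sizes, with an optimal LP solution in place of the optimal schedule, and with $G$ taken from Lemma~\ref{lem:e}. The last sentence of Proposition~\ref{prop:bounded} gives $\gap_m\le\rho+O(\eps)$. Together with \eqref{eq:range}, this shows that $\gap_m\to\rho$. Theorems~\ref{thm:gap}, \ref{thm:alg} and~\ref{thm:hard} follow.

\end{document}
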